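# Capacitated facility location has no small linear or semidefinite relaxation with bounded gap

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kolliopoulos and Moysoglou proved exponential size lower bounds for constant-gap relaxations of metric capacitated facility location, first in the natural variables and later for a restricted class of extended formulations. We remove all restrictions on the variables. With $N$ facilities, every linear formulation with constant, or even polynomial, integrality gap has size $2^{\Omega(N)}$. This is optimal up to the constant in the exponent. Every semidefinite formulation with constant gap has size $2^{\Omega(N^{1/6})}$. Both bounds hold for uniform capacities, unit demands, opening costs in $\{0,1\}$ and metrics on two points.

## 1. Results

### The model

The problem $\mathrm{CFL}(N,M,U)$ has $N$ facilities of capacity $U$ and $M\le NU$ clients of unit demand. A *solution* opens some facilities and assigns every client to an open one, respecting capacities. An *objective* $c$ consists of nonnegative opening costs and metric connection costs. In a *two-point objective*, all facilities and clients lie at two points at distance 1, and all opening costs are 0 or 1.

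Following [BPZ], a *formulation of size $r$* consists of:

- a region $\mathcal F$, which is either a polyhedron given by $r$ inequalities and any number of equations (LP), or an affine section of the cone of $r\times r$ positive semidefinite (PSD) matrices (SDP);
- a point $y_S\in\mathcal F$ for each solution $S$;
- an affine function $\hat c$ for each objective $c$, with $\hat c(y_S)=c(S)$ for all $S$.

It has *gap at most $g$* if $\inf_{\mathcal F}\hat c\ge \mathrm{OPT}(c)/g$ for every $c$. This covers the natural encoding and all extended formulations. As in [KM13], the region may depend on $(N,M,U)$ but not on the costs.

### Previous work

Kolliopoulos and Moysoglou [KM13] proved that a constant-gap LP *in the natural variables* needs $2^{\Omega(\sqrt N\log N)}$ inequalities. Their instances have $M=\Theta(N^2)$.

The strongest later bound we know is due to the same authors [KM15]. It is $2^{\Omega(N)}$, for gaps up to order $N$. It applies to extended formulations with a *mixed-linear section*, meaning that once the open facilities are fixed, the extra variables are affine in the assignment variables. They left the extension to arbitrary formulations open. For SDPs, the only earlier bound we know concerns the semidefinite Lovász–Schrijver hierarchy for mixed programs [KM16].

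On the positive side, An, Singh and Svensson [ASS] gave a constant-gap LP of exponential size.

### New results

**Theorem 1.** For every integer $C\ge1$ there are $c,C'>0$ such that the following holds for all large $N$ and all integers $2\le g\le N^C$. There are $U\le(g\log N)^{C'}$ and $M\le NU$ for which every LP formulation of $\mathrm{CFL}(N,M,U)$ with gap at most $g$ has size at least $2^{cN}$.

**Theorem 2.** There are $c,C'>0$ such that the following holds for all large $N$ and all integers $2\le g\le N^{1/6}$. There are $U\le N^{C'}$ and $M\le NU$ for which every SDP formulation of $\mathrm{CFL}(N,M,U)$ with gap at most $g$ has size at least $\exp\big(c\,(N/g^5)^{1/6}\big)$.

Both theorems use the gap assumption only for two-point objectives. For constant $g$, Theorem 1 needs only $N\,\mathrm{polylog}\,N$ clients, so its bound is also nearly exponential in the number of clients.

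Theorem 1 is optimal up to the constant $c$. For each set of open facilities, the assignments form an integral transportation polytope. Balas's formulation of a union of polytopes [Bal] therefore gives an exact LP of size $2^N(NM+N+1)$. We do not claim that the exponent $1/6$ in Theorem 2 is optimal.

### Method

We turn a small formulation into a low-degree representation of a function, and then show that no such representation exists. This strategy comes from [CLRS, LRS].

Our function lives on a flow problem in an expander. One unit of supply must be absorbed, and each absorbing position costs 1, however much it absorbs. Sections 2–4 embed this problem in CFL. Sections 5 and 6 average out the flows and prove the degree bounds.

Lemma 4 is a variant of the product-averaging theorem in OpenAI's semidefinite lower bound for perfect matching [OAI]. It uses the same potential, the Frobenius norm of a weighted Gram matrix. Our pool gadget is analogous to the cells with hidden terminals used there. We prove the versions we need.

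**Notation.** Logarithms are base 2, and $\langle A,B\rangle=\operatorname{tr}(A^{\mathsf T}B)$. For a matrix-valued function on a probability space, $\|f\|_2^2=\mathbb E\|f\|_F^2$. Finite sets carry the uniform measure.

## 2. Factorization and lifting

The first lemma is standard [Yan, GPT, BDP].

**Lemma 3.** Take a formulation of size $r$ and gap at most $g$, where $g\ge2$, and a family of two-point objectives with $\mathrm{OPT}\ge1$. There are PSD matrices $A(c),B(S)$ with
$$\langle A(c),B(S)\rangle=c(S)-1/g,\qquad \|A(c)\|_F\le r+1,\qquad \|B(S)\|_F\le N+M .$$
For an LP they can be taken diagonal.

*Proof.* The affine function $\hat c-1/g$ is nonnegative on $\mathcal F$. For an LP, Farkas' lemma writes it as a nonnegative combination of the $r$ slacks and the constant 1. For an SDP, pass to the smallest face of the cone containing $\mathcal F$. Slater's condition holds there, so duality writes the function as $\langle Y,\cdot\rangle+y_0$ with $Y\succeq0$ and $y_0\ge0$. In both cases we get factors of order at most $r+1$.

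Restrict to the span of the ranges of the $A(c)$. Let $\bar A$ maximize the determinant on their convex hull. First-order optimality gives $\operatorname{tr}(\bar A^{-1}A(c))\le r+1$. Replace $A$ by $\bar A^{-1/2}A\bar A^{-1/2}$ and $B$ by $\bar A^{1/2}B\bar A^{1/2}$. The new traces are at most $r+1$ and $\langle\bar A,B\rangle\le N+M$, and the trace of a PSD matrix bounds its Frobenius norm. ∎

A *gadget* has a finite input set $\mathcal A$, a finite alphabet $Z$, a random seed $b$, and a probability distribution $\mu_{b,z}$ on $\mathcal A$ for each $b$ and each $z\in Z$. Write $\mu_{b,z}f$ for the mean of $f$ under $\mu_{b,z}$. The gadget is *$\lambda$-hiding* if $\mathbb E_b\,\mu_{b,z}$ is uniform for every $z$, and
$$\big(\mathbb E_b(\mu_{b,z}f-\mu_{b,z'}f)^2\big)^{1/2}\le\lambda|Z|^{-2}\|f\|_2 \tag{1}$$
for all $z,z'\in Z$ and $f:\mathcal A\to\mathbb R$. Summing squares over entries extends (1) to matrix-valued $f$.

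**Lemma 4.** Take $\lambda_i$-hiding gadgets with independent seeds, and numbers $\gamma_i>0$. Put
$$\mu_{b,z}=\bigotimes_i\mu_{b_i,z_i},\qquad w(z)=\bigotimes_i(\mathbf e_*+\gamma_i\mathbf e_{z_i}),$$
where the $i$-th factor of $w$ lies in $\mathbb R^{\{*\}\cup Z_i}$. For every PSD-valued function $A$ on $\prod_i\mathcal A_i$ there are PSD matrices $G(b)$ such that
$$\mu_{b,z}A=(w(z)\otimes I)^{\mathsf T}G(b)\,(w(z)\otimes I)\quad\text{for all } b,z,$$
and
$$\|G\|_2\le\|A\|_2\prod_i(1+\lambda_i/\gamma_i^2).$$
If $A$ is diagonal, $G$ can be taken diagonal.

*Proof.* We use the following inequality of Powers–Størmer type, for PSD matrices $X,Y$:
$$\|(X-Y)^2\|_F\le\|X^2-Y^2\|_F. \tag{2}$$
To prove it, let $u$ be a unit eigenvector of $X-Y$ with eigenvalue $\theta$. Then $|u^{\mathsf T}(X^2-Y^2)u|=|\theta|\,u^{\mathsf T}(X+Y)u\ge\theta^2$. Square this and sum over an orthonormal eigenbasis.

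First consider one gadget. Put $A_z=\mu_{b,z}A$ and fix a letter $0\in Z$. Form the block row
$$W=\big[\,A_0^{1/2},\ \big(\gamma^{-1}(A_z^{1/2}-A_0^{1/2})\big)_{z\in Z}\,\big]$$
and set $G=W^{\mathsf T}W$. Since $W(w(z)\otimes I)=A_z^{1/2}$, the required identity holds. By (2) and $\|G\|_F=\|WW^{\mathsf T}\|_F$,
$$\|G\|_F\le\|A_0\|_F+\gamma^{-2}\sum_{z,z'}\|A_z-A_{z'}\|_F. \tag{3}$$

If $A$ is diagonal, let $A_*$ be the entrywise minimum of the $A_z$. Take instead the block-diagonal $G$ with blocks $A_*$ and $\gamma^{-2}(A_z-A_*)$. The identity and (3) hold again.

Take $L^2$ norms over $b$ in (3). Jensen's inequality and (1) give $\|G\|_2\le(1+\lambda/\gamma^2)\|A\|_2$.

For several gadgets, apply this step to one input coordinate at a time, treating earlier seeds and later inputs as parameters. The next seed is independent of these parameters. The identity is linear in $G$, so it survives later averaging. ∎

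## 3. Three gadgets

Throughout this section $0<\lambda\le1$.

### The pointer gadget

The input set is $[\kappa]$, where $|Z|$ divides $\kappa$. The seed is a uniformly random map $b:[\kappa]\to Z$ with fibres of equal size, and $\mu_{b,z}$ is uniform on $b^{-1}(z)$.

The variance bound for sampling without replacement gives $\mathbb E_b(\mu_{b,z}f-\mathbb Ef)^2\le(|Z|/\kappa)\|f\|_2^2$. So this gadget is $\lambda$-hiding when $\kappa\ge4|Z|^5/\lambda^2$.

### The flow gadget

The alphabet is $\{-Q,\dots,Q\}$, with $Q\ge2$. Fix integers $u_1,\dots,u_{2k}$. The input $a$ and the uniform seed $b$ lie in $\{0,1\}^{2k}$. The distribution $\mu_{b,z}$ is uniform on
$$\Big\{a:\ \sum_i(a_i\oplus b_i)u_i=2z\Big\}.$$

**Lemma 5.** One can choose $k=O(\log(Q/\lambda))$ and $|u_i|\le(Q/\lambda)^{O(1)}$ so that these sets are nonempty and the gadget is $\lambda$-hiding.

*Proof.* Let $V$ be a large integer and $k=\lceil32\ln V\rceil$. Choose $u_1,\dots,u_k$ independently and uniformly from $[V]$, and put $u_{k+i}=-u_i$. Define
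$$\Phi(t)=\prod_{i\le k}\frac{7+\cos2\pi u_it}{8}.$$
For $1/V\le|t|\le1/2$, the geometric sum formula gives $|\mathbb E\cos2\pi u_it|\le1/2$, so $\mathbb E\,\Phi(t)\le(15/16)^k\le V^{-2}$. We may therefore fix $u$ with $\int_{-1/2}^{1/2}|t|\Phi(t)\,dt\le2V^{-2}$.

For $I\subseteq[2k]$ and uniform $\beta\in\{0,1\}^{2k}$, put
$$P_z(I)=\mathbb E\Big[(-1)^{\sum_{i\in I}\beta_i}\,\mathbf 1[\langle\beta,u\rangle=2z]\Big]=\int_0^1e^{-4\pi \mathrm izt}\prod_{i\le2k}\frac{1\pm e^{2\pi \mathrm iu_it}}2\,dt ,$$
where the sign is minus for $i\in I$. The factors $i$ and $k+i$ together have modulus at most
$$\frac{1+|\cos2\pi u_it|}2\le\frac{7+\cos4\pi u_it}8 .$$
So the whole product has modulus at most $\Phi(2t)$. It follows that
$$|P_z(I)-P_0(I)|\le2\pi Q\int_{-1/2}^{1/2}|t|\Phi(t)\,dt\le4\pi Q/V^2 .$$

Next, $P_0(\emptyset)$ is the collision probability of a random variable with at most $kV+1$ values, so $P_0(\emptyset)\ge1/(kV+1)$. Take $V$ to be about a large fixed power of $Q/\lambda$. Then $P_z(\emptyset)>0$, and
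$$\left|\frac{P_z(I)}{P_z(\emptyset)}-\frac{P_0(I)}{P_0(\emptyset)}\right|\le\frac{8\pi Q(kV+1)}{V^2}\le\frac{\lambda}{2(2Q+1)^2}.$$
The operator $f\mapsto(b\mapsto\mu_{b,z}f)$ is a convolution on $\mathbb Z_2^{2k}$ with eigenvalues $P_z(I)/P_z(\emptyset)$. This gives (1). The marginals are uniform because $b$ is. ∎

### The pool gadget

Each letter $z$ names a $t$-element subset $T_z$ of a set $\mathcal T$ of *terminals*. Let $k'\ge1$, $U\ge|\mathcal T|$ and $h=k'U+t$. The *pool* is a set of $3h$ elements. It contains $\mathcal T$ and further disjoint $U$-element sets $C_{i,j}$, for $i\in[k']$ and $j\in\{0,1\}$.

An input is a pair $(\beta,J)$, where $\beta\in\{0,1\}^{k'}$ and $J$ is an $h$-subset of the pool. The seed is a uniform permutation $\rho$ of the pool. Under $\mu_{\rho,z}$, the vector $\beta$ is uniform and
$$J=\rho\Big(T_z\cup\bigcup_iC_{i,\beta_i}\Big).$$

**Lemma 6.** This gadget is $\lambda$-hiding if $4t/\sqrt U+4\cdot2^{-k'}\le\lambda^2/|Z|^4$.

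*Proof.* The marginals are clearly uniform. For real functions $f,f'$ on $h$-subsets, the mean $\mathbb E_\rho f(\rho I)f'(\rho I')$ depends only on $j=|I\cap I'|$. Call it $\phi(j)$. We claim that
$$|\phi(j+1)-\phi(j)|\le2\|f\|_2\|f'\|_2/\sqrt U\qquad(0\le j\le h-U). \tag{4}$$

Choose disjoint sets $O,F,F'$ of sizes $j$, $h-j-1$ and $h-j-U$. Choose $2U$ further elements $y_i^0,y_i^1$ for $i\in[U]$. All of these fit in the pool. For $i\in[U]$ and $\varepsilon\in\{0,1\}^U$, put
$$I_i=O\cup F\cup\{y_i^0\},\qquad I'_\varepsilon=O\cup F'\cup\{y_i^{\varepsilon_i}:i\in[U]\}.$$
Then $|I_i\cap I'_\varepsilon|=j+1-\varepsilon_i$, and so
$$\frac U2\big(\phi(j+1)-\phi(j)\big)=\mathbb E_{\rho,\varepsilon}\Big[f'(\rho I'_\varepsilon)\sum_i(-1)^{\varepsilon_i}f(\rho I_i)\Big].$$
By Cauchy–Schwarz, the right side has modulus at most $\sqrt U\|f\|_2\|f'\|_2$. This proves (4).

Now let $f$ be a function of $(\beta,J)$, and let $\phi_{\beta\beta'}$ be the function $\phi$ for $f(\beta,\cdot)$ and $f(\beta',\cdot)$. With $j=U\cdot|\{i:\beta_i=\beta'_i\}|$,
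$$\mathbb E_\rho(\mu_{\rho,z}f-\mu_{\rho,z'}f)^2=2\,\mathbb E_{\beta,\beta'}\big[\phi_{\beta\beta'}(j+t)-\phi_{\beta\beta'}(j+|T_z\cap T_{z'}|)\big].$$
If $\beta\ne\beta'$, then $j+t\le h-U$. By (4), these pairs contribute at most $4t\|f\|_2^2/\sqrt U$. The pairs with $\beta=\beta'$ contribute at most $4\cdot2^{-k'}\|f\|_2^2$. ∎

## 4. Embedding a flow problem

### The graph

For $n\ge2$, fix a loopless multigraph $\mathcal G=(V,E)$ on $n$ vertices in which every set $B$ of at most $n/2$ vertices has at least $3|B|$ boundary edges. Standard expanders with repeated edges achieve this with maximum degree at most an absolute constant $\Delta$.

**Lemma 7.** If $E'\subseteq E$ and $|E'|\le n/4$, there is $W\subseteq V$ with $|W|\le|E'|/2$ such that any two vertices outside $W$ are at distance $O(\log n)$ in $\mathcal G-E'$.

*Proof.* Let $W$ be inclusion-maximal among the sets of size at most $n/2$ that have at most $|W|$ boundary edges in $\mathcal G-E'$. Then $3|W|-|E'|\le|W|$, which gives the size bound.

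Let $B$ be nonempty and disjoint from $W$, with $|B|\le n/4$. By maximality, more than $|B|$ edges of $\mathcal G-E'$ lead from $B$ to vertices outside $B\cup W$. So balls in $\mathcal G-E'-W$ grow by a factor $1+1/\Delta$ per step until they exceed $n/4$ vertices.

A set $B$ with $n/4<|B|\le n/2$ has at least $3|B|-|E'|\ge|B|$ boundary edges in $\mathcal G-E'$. So the growth continues in $\mathcal G-E'$ past $n/2$ vertices, and any two such balls meet. ∎

### The flow problem

Orient the edges and fix a root $v_0$. For $z\in\mathbb Z^E$, let $\partial z\in\mathbb Z^V$ be outflow minus inflow.

Take $m\ge n$ *positions* and place each at a vertex, with at most $\ell$ per vertex. Position $p$ has a set $\Xi_p\subseteq\{-Q,\dots,Q\}$ with $0\in\Xi_p$ and $|\Xi_p|\le L$, where $Q,L\ge2$. For $x\in\mathbb Z^m$, put
$$s(x)=|\{p:x_p>0\}|,\qquad\sigma(x)_v=\mathbf 1[v=v_0]-\sum_{p\text{ at }v}x_p .$$
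Call $(x,z)$ *feasible* if $x\in\prod_p\Xi_p$, $\|z\|_\infty\le Q$ and $\partial z=\sigma(x)$. Feasibility forces $\sum_px_p=1$, and hence $s(x)\ge1$.

A *conjunction* $\tau(x,z)$ is the indicator that certain coordinates take prescribed values in their ranges. Its *weight* is the number of positions it reads plus $\ell$ times the number of edges it reads.

**Proposition 8.** Let $3\le D\le m$ and $P=Q(Lm/D)^\ell$. There is
$$N_0=O\big(mL^5(m/D)^4+n\log P\big)$$
such that for each $N\ge N_0$ there are $U\le P^{O(1)}$ and $M\le NU$ with the following property. The implied constants are absolute.

Suppose $\mathrm{CFL}(N,M,U)$ has a formulation of size $r$ and gap at most $g$, where $g\ge2$ and $(r+1)(N+M)\le e^{D/2}$. Then there is a PSD matrix $\Gamma$, indexed by the conjunctions of weight at most $D$ and with diagonal entries at most $e^D$, such that
$$\Big|\sum_{\tau,\tau'}\Gamma_{\tau\tau'}\,\tau(x,z)\,\tau'(x,z)-\big(s(x)-1/g\big)\Big|\le e^{-D} \tag{5}$$
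for every feasible $(x,z)$. For an LP, $\Gamma$ is diagonal.

*Proof.* Put $\alpha=D/(100(m+2n+|E|))$, so that $\alpha=\Omega(D/m)$. Every gadget below has a parameter $\gamma\le1$ and is chosen to be $\alpha\gamma^2$-hiding. Each gadget therefore contributes a factor $1+\alpha$ in Lemma 4.

**Step 1: blocks and sites.** Give each position $p$ a pointer gadget with alphabet $\Xi_p$ and $\gamma_p^2=\alpha$. It has $\kappa_p=O(L^5\alpha^{-4})$ inputs. Give each edge $e$ a flow gadget with $\gamma_e^2=100^{1-\ell}\alpha$. By Lemma 5, it has $k=O(\log P)$ and $|u_i|\le P^{O(1)}$. Let $a$ and $b$ denote the joint input and joint seed of all these gadgets.

We organize the gadgets into *blocks* of *sites*. The input $a$ selects one site in each block, and the seed $b$ gives each site a value.

- Position $p$ gives one block with sites $[\kappa_p]$. Site $i$ has value $2b_p(i)$. The block is incident to the vertex of $p$, with sign $+$.
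- Edge $e$ gives $2k$ blocks, each with sites $0$ and $1$. Site $j$ of block $i$ has value $(j\oplus b_{e,i})u_i$. These blocks are incident to the tail of $e$ with sign $+$ and to its head with sign $-$.

Call $(a,b)$ *balanced* if, at each vertex $v$, the signed values of the selected sites sum to $2\cdot\mathbf 1[v=v_0]$. Let $s(a,b)$ count the positions whose selected site has positive value. By construction:

$(\ast)$ If $(x,z)$ is feasible and $a$ is in the support of $\mu_{b,(x,z)}$, then $(a,b)$ is balanced and $s(a,b)=s(x)$.

**Step 2: pools.** Let $X$ be an integer with $2\le X\le P^{O(1)}$ that bounds the modulus of every possible value. At vertex $v$, create a list of $2X$ terminals for every site of every incident block.

A letter of the alphabet $Z_v$ specifies one site and one possible value $\xi$ for each block incident to $v$, with the signed values summing to $2\cdot\mathbf 1[v=v_0]$. The letter names the set consisting of the first $X\pm\xi$ terminals of each specified site, where $\pm$ is the sign of the block at $v$. If $d_v$ blocks are incident to $v$, every named set has the same size
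$$t_v=Xd_v+2\cdot\mathbf 1[v=v_0].$$
A balanced pair $(a,b)$ determines a letter $\omega_v(a,b)\in Z_v$ at each vertex.

Give $v$ a pool gadget with alphabet $Z_v$ and $\gamma_v^2=\alpha/|Z_v|$. We have
$$|Z_v|\le(L\max_p\kappa_p)^\ell\,4^{2k\Delta}\le P^{O(1)}.$$
By Lemma 6, all pools can use a common $k'=O(\log P)$ and a common $U$ with $2X\le U\le P^{O(1)}$.

**Step 3: the instance.** Every pool element is a client. All facilities have capacity $U$, and they are of four kinds.

- Each site has a *main* facility. It comes with additional *private* clients: $U-X$ for a position site and $U-2X$ for an edge site.
- Each position site also has a *reserve* facility.
- Each pool has one *mixing* facility for each set $C_{i,j}$.
- Each pool has $3(k'+1)$ *dump* facilities, enough to serve the whole pool.

Let $N_0$ be the number of these facilities. It satisfies the stated bound. Add further dump facilities to reach $N$.

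*Objectives.* Given $a$ and pool inputs $(\beta,J)=(\beta_v,J_v)_v$, define a two-point objective $c(a,\beta,J)$. Call the two points *inside* and *outside*. Place inside:

- the facilities and private clients of the selected sites;
- in each pool $v$, the clients in $J_v$ and the mixing facilities of the sets $C_{i,\beta_{v,i}}$.

Place everything else outside. Inside reserve facilities cost 1, and all other facilities are free.

The number of inside clients exceeds the capacity of the free inside facilities by $\sum_v(t_v-Xd_v)=2$. So every solution either opens a facility of cost 1 or connects a client at distance 1. Hence $\mathrm{OPT}\ge1$.

*Solutions.* Given $b$ and pool seeds $\rho=(\rho_v)_v$, define a solution $S(b,\rho)$.

- Open all facilities except the reserves at sites of value at most 0.
- Send private clients to their main facility.
- In each pool $v$, send $\rho_v(C_{i,j})$ to the mixing facility of $C_{i,j}$.
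- For each site of value $\xi$ and each incident vertex $v$, send to the site the $\rho_v$-images of its first $X\pm\xi$ terminals at $v$.
- Send all remaining clients to dumps.

An edge site receives exactly $2X$ pool clients, which fit in its main facility. A position site receives $X+\xi$ pool clients, and needs its reserve only if $\xi>0$. So this is a valid solution.

Suppose $(a,b)$ is balanced and $(\beta,J)$ is in the support of $\mu_{\rho,\omega(a,b)}$. Then every client is served at its own point. So the cost of $S(b,\rho)$ under $c(a,\beta,J)$ is exactly $s(a,b)$.

**Step 4: averaging over the pools.** Take the factors $A(a,\beta,J)$ and $B(b,\rho)$ from Lemma 3. For each fixed $a$, apply Lemma 4 to the pool gadgets. This gives matrices $G(a,\rho)$ such that, for all balanced $(a,b)$ and all $\rho$,
$$s(a,b)-1/g=\langle G(a,\rho),\ ww^{\mathsf T}\otimes B(b,\rho)\rangle,\qquad w=w(\omega(a,b)).$$
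Fix $\rho$ with $\|G(\cdot,\rho)\|_2\le(r+1)(1+\alpha)^n$.

The letter $\omega_v(a,b)$ is the only letter whose sites agree with $a$ and whose values agree with $b$. Let $\psi_v(b)=\mathbf e_*+\gamma_v\sum_\omega\mathbf e_\omega$, summed over the letters whose values agree with $b$. Let $\Pi_v(a)$ be the coordinate projection onto $*$ and the letters whose sites agree with $a$. Taking tensor products over $v$ gives
$$w=\Pi(a)\psi(b),\qquad\|\psi(b)\|^2\le(1+\alpha)^n.$$

Put $A'(a)=(\Pi(a)\otimes I)\,G(a,\rho)\,(\Pi(a)\otimes I)$ and $B'(b)=\psi(b)\psi(b)^{\mathsf T}\otimes B(b,\rho)$. These matrices are PSD, and
$$s(a,b)-1/g=\langle A'(a),B'(b)\rangle\qquad\text{for balanced }(a,b).$$
They satisfy $\|A'\|_2\le(r+1)(1+\alpha)^n$ and $\|B'(b)\|_F\le(N+M)(1+\alpha)^n$. For an LP, $A'$ is diagonal.

**Step 5: averaging over $a$.** Apply Lemma 4 to $A'$, using the pointer and flow gadgets. Call the result $G'$, and fix $b$ with $\|G'(b)\|_F\le\|G'\|_2$. Define a PSD matrix $\Gamma'$ by
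$$y^{\mathsf T}\Gamma'y=\langle G'(b),\,yy^{\mathsf T}\otimes B'(b)\rangle .$$
It is diagonal for an LP. Its operator norm is at most
$$(r+1)(N+M)(1+\alpha)^{m+2n+|E|}\le e^{0.51D}.$$
By $(\ast)$, every feasible $(x,z)$ satisfies $s(x)-1/g=w^{\mathsf T}\Gamma'w$, where now $w=w(x,z)$.

The coordinates of $w$ are indexed by conjunctions. Coordinate $\tau$ equals $\gamma_\tau\,\tau(x,z)$, where $\gamma_\tau\le1$ is the product of the parameters of the coordinates that $\tau$ reads. Let $\bar w$ keep only the conjunctions of weight at most $D$. Then $\|w\|^2\le e^{D/100}$, and
$$\|w-\bar w\|^2\le100^{-D}\prod_p(1+100\gamma_p^2)\prod_e(1+100^\ell\gamma_e^2)\le(e/100)^D .$$
So replacing $w$ by $\bar w$ changes the quadratic form by at most $2e^{0.515D}(e/100)^{D/2}\le e^{-D}$. Take $\Gamma_{\tau\tau'}=\gamma_\tau\gamma_{\tau'}\Gamma'_{\tau\tau'}$. ∎

## 5. Linear formulations

### A subsampling lemma

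Fix an integer $t\ge1$, and put $T=2001t$ and $\delta=1/250$. We consider multisets over $\{\pm2^j:0\le j\le t\}$. A multiset $\mathbf n$ is *admissible* if its elements sum to 1 and $|\mathbf n|\le T$.

For a function $h$ on multisets, let $\bar h(\mathbf n)$ be the mean of $h$ on the random submultiset that keeps each element of $\mathbf n$ independently with probability $\delta$.

The empty multiset is not admissible. The lemma says that for nonnegative $h$, its value there is nevertheless nearly determined by the admissible values of $\bar h$.

**Lemma 9.** There are reals $\Lambda_{\mathbf n}$, indexed by the admissible multisets, with $\sum|\Lambda_{\mathbf n}|\le6^{t+1}$ and the following property. If $h\ge0$ and $\bar h(\mathbf n)\le3|\mathbf n|$ for all admissible $\mathbf n$, then
$$\Big|h(\emptyset)-\sum_{\mathbf n}\Lambda_{\mathbf n}\bar h(\mathbf n)\Big|\le C_02^{-t},$$
where $C_0$ is an absolute constant.

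*Proof.* We first bound $h$. Let $\mathbf b$ be a multiset with $|\mathbf b|=d\le3t+1$. Form an admissible multiset from the element 1, 250 copies of $\mathbf b$, and 250 copies of its negation. Its subsample equals $\mathbf b$ with probability at least
$$(250\delta)^d(1-\delta)^{500d+1}\ge9^{-d}/2.$$
Since $h\ge0$, we get $h(\mathbf b)\le6(500d+1)9^d\le C_110^d$, with $C_1$ absolute.

Take one variable $Y_\nu$ for each $\nu\in\{\pm2^j\}$. We work in the commutative Banach algebra of power series with norm $\|f\|=\sum_{\mathbf b}|f_{\mathbf b}|10^{|\mathbf b|}$. Put $y_\nu=1-\delta+\delta Y_\nu$, so that $\|y_\nu-1\|=11\delta$.

Define a linear functional on polynomials of degree at most $3t+1$ by $\mathcal H(Y^{\mathbf b})=h(\mathbf b)$. Then
$$|\mathcal H(f)|\le C_1\|f\|,\qquad\mathcal H(y^{\mathbf n})=\bar h(\mathbf n),\qquad \mathcal H(1)=h(\emptyset).$$
It therefore suffices to find $\Lambda=\sum\Lambda_{\mathbf n}y^{\mathbf n}$ of degree at most $3t+1$, supported on multisets of sum 1, with $\sum|\Lambda_{\mathbf n}|\le6^{t+1}$ and $\|\Lambda-1\|\le3\cdot2^{-t}$.

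The monomials $u_j=y_{-2^j}^2\,y_{2^{j+1}}$ and $u'_j=y_{-2^j}\,y_{2^j}$ correspond to multisets of sum 0. Use the binomial series to expand, in a scalar variable $\theta$,
$$y_1\prod_{j=0}^{t-1}\big(1+\theta(u_j-1)\big)^{2^{-j-1}}\big(1+\theta(u'_j-1)\big)^{-2^{-j}}=\sum_{d\ge0}\theta^d\Phi_d .$$
Each $\Phi_d$ is a polynomial in $y$ of degree at most $3d+1$, all of whose monomials have sum 1. Put $\Lambda=\sum_{d\le t}\Phi_d$.

The absolute values of the exponents sum to less than 3. Also, the coefficients of $(1+\theta)^a$ are dominated in modulus by those of $(1-\theta)^{-|a|}$. So in any submultiplicative norm in which all $u_j-1$ and $u'_j-1$ have norm at most $\varepsilon$,
$$\|\Phi_d\|\le\|y_1\|\binom{d+2}2\varepsilon^d\le\|y_1\|(3\varepsilon)^d .$$
In the $\ell_1$ norm of the $y$-coefficients we can take $\varepsilon=2$, which gives $\sum|\Lambda_{\mathbf n}|\le6^{t+1}$. In the Banach algebra we can take $\varepsilon=(1+11\delta)^3-1<1/6$, which gives $\|\Phi_d\|\le2^{1-d}$.

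Thus the series converges at $\theta=1$, to an element within $2^{1-t}$ of $\Lambda$. Each $\log y_\nu$ is defined by its power series, and the logarithm of the product telescopes:
$$\log y_1+\sum_{j<t}\big(2^{-j-1}\log y_{2^{j+1}}-2^{-j}\log y_{2^j}\big)=2^{-t}\log y_{2^t}.$$
Since $\|\log y_{2^t}\|<1/20$, the sum of the series is within $2^{-t}$ of 1. ∎

### Proof of Theorem 1

**Parameters.** Let $t=\lceil\log g\rceil+t_0$, where $t_0$ is a large absolute constant. Put
$$\eta=2^{-5t},\qquad q=2^{\lceil(t+1)/(2C)\rceil},\qquad L_0=5C+1 .$$
Then $2^t<q^{2C}=O(g)$, and so $q=O(\sqrt N)$. Constants in this choice of parameters may depend on $C$.

Let $m$ be the largest power of two below $c_1N$, for a small constant $c_1=c_1(C)$, and let $D=\lfloor m/1000\rfloor$. Give the positions labels in $[2q]$, using every label equally often. If $p$ has label $d$, let $\Xi_p$ consist of the sums of at most $2L_0$ terms from $\{\pm dq^i:0\le i<2C\}$. Then $L=O(1)$, and all elements of $\Xi_p$ have modulus $O(g)$.

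Call $x\in\prod_p\Xi_p$ *sparse* if $\sum_px_p=1$ and $x$ has at most $2T$ nonzero entries. For sparse $x$ we have $\|\sigma(x)\|_1=O(g\log g)$. Let $Y$ be a large constant integer multiple of $g\lceil\log g\rceil\log m$, and set
$$R=Y\log m/\eta,\qquad Q=R\log m,\qquad\ell=\lceil\log Q\rceil,\qquad n=\lceil m/\ell\rceil .$$

In Proposition 8 we now have $P=Q^{O(1)}=(g\log N)^{O(1)}$ and $N_0=O(m)$. So $N_0\le N$ if $c_1$ is small. Since $M\le N^{O(1)}$, it suffices to derive a contradiction from $(r+1)(N+M)\le e^{D/2}$. Under this assumption, (5) holds with a diagonal $\Gamma$. For large $N$ we also have $e^{-D}\le\eta$.

**Step 1: removing the flows.** We construct functions $H_\tau\ge0$ on $\mathbb Z^m$, each depending on a set $S_\tau$ of at most $D$ positions, such that
$$H(x):=\sum_\tau H_\tau(x)=s(x)-1/g+O(T\eta)\qquad\text{for sparse }x. \tag{6}$$
The constant in (6) is absolute.

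Let $\varphi(z)=\exp(-\|z\|^2/2R^2)$, and write $\varphi(\cdot)$ of a set for the sum over that set. Let $\mathcal L=\{z\in\mathbb Z^E:\partial z=0\}$. For every real vector $u$ we have the standard bounds (cf. [Ban])
$$\varphi(u)\varphi(\mathcal L)\le\varphi(\mathcal L+u)\le\varphi(\mathcal L). \tag{7}$$
The left bound follows by pairing $z$ with $-z$, and the right one by Poisson summation.

For sparse $x$, define the measure $\nu_x(z)=\varphi(z)/\varphi(\mathcal L)$ on the integer flows with $\partial z=\sigma(x)$. Routing along shortest paths gives one such flow of $\ell_1$ norm at most $Y$. So by (7), the total mass of $\nu_x$ lies between $e^{-Y^2/2R^2}$ and 1.

Completing the square and using (7) gives $\sum_z\nu_x(z)\exp(\theta z_e)\le\exp(\theta^2R^2/2)$ for every real $\theta$. Hence
$$\nu_x(|z_e|>Q/2)\le2\exp(-(\log m)^2/8).$$
Since $\eta\ge N^{-O(1)}$, the box $\|z\|_\infty\le Q/2$ has mass at least $1-\eta$ for large $N$.

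Let $I_\tau(x)$ be the sum of $\nu_x(z)\tau(x,z)$ over $\|z\|_\infty\le Q$. Let $I^\circ_\tau(x)$ be the same sum over $\|z\|_\infty\le Q/2$.

The conjunction $\tau$ reads at most $D/\ell\le n/4$ edges. Apply Lemma 7 to these edges to get $W$. Let $S_\tau$ consist of the positions read by $\tau$ and the positions placed in $W$. Then $|S_\tau|\le D$.

Suppose that sparse vectors $x,x'$ agree on $S_\tau$. Then $\sigma(x')-\sigma(x)$ has sum 0 and vanishes on $W$. By Lemma 7, it equals $\partial f$ for an integer flow $f$ that avoids the edges read by $\tau$ and has $\|f\|_1\le Y$. For $\|z\|_\infty\le Q/2$ we then have
$$\|z+f\|_\infty\le Q,\qquad\tau(x',z+f)=\tau(x,z),\qquad\frac{\varphi(z+f)}{\varphi(z)}\ge e^{-QY/R^2}\ge1-\eta .$$
Thus $I_\tau(x')\ge(1-\eta)I^\circ_\tau(x)$.

For any $x\in\mathbb Z^m$, define $H_\tau(x)$ as $\Gamma_{\tau\tau}$ times the minimum of $I_\tau(x')$ over the sparse $x'$ that agree with $x$ on $S_\tau$. Set it to 0 if there are none. For sparse $x$,
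$$(1-\eta)\sum_\tau\Gamma_{\tau\tau}I^\circ_\tau(x)\le H(x)\le\sum_\tau\Gamma_{\tau\tau}I_\tau(x).$$
Now (6) follows from (5), the mass bounds, and $s(x)\le2T$.

**Step 2: packets.** A *packet of type $\pm2^j$*, for $0\le j\le t$, is a random vector in $\mathbb Z^m$ with two nonzero entries. It is generated as follows.

1. Write $2^j=d'q^i$ with $1\le d'<q$ and $0\le i<2C$.
2. Choose $d\in[q]$ uniformly.
3. Put $\pm(d+d')q^i$ at a uniformly random position of label $d+d'$.
4. Put $\mp dq^i$ at a uniformly random position of label $d$.

The entries sum to $\pm2^j$, and any given position is touched with probability at most $4/m$.

Call a collection of packets *light* if no position is touched by more than $L_0$ of them. Take at most $T$ independent packets, each touching any given position with probability at most $8/m$. For large $N$, they fail to be light with probability at most
$$m(8T/m)^{L_0+1}\le\eta. \tag{8}$$

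Given an admissible $\mathbf n$, draw one independent packet for each of its elements, and let $x$ be their sum. Fix $\tau$. A packet touches $S_\tau$ with probability at most $4D/m\le\delta$. *Mark* every packet that does. Mark each other packet using an independent coin, whose bias depends on its type, so that every packet is marked with total probability exactly $\delta$. Then $H_\tau(x)$ depends only on the marked packets.

Let $h_\tau(\mathbf b)$ be the mean of
$$H_\tau(x)\cdot\mathbf 1[\text{the marked packets are light}],$$
given that the marked packets have types $\mathbf b$. This does not depend on $\mathbf n$. Put $h=\sum_\tau h_\tau\ge0$. We claim that
$$\mathbb E\big[H(x)\mathbf 1[\text{all packets together are light}]\big]\le\bar h(\mathbf n)\le\frac{\mathbb E\big[H(x)\mathbf 1[x\text{ is sparse}]\big]}{1-\eta}.$$

The left bound holds because a subcollection of a light collection is light. For the right bound, fix $\tau$ and condition on the marked packets. The unmarked packets are independent, and each touches a given position with probability at most $8/m$. By (8) they are light with probability at least $1-\eta$. If both collections are light, then $x$ is sparse. Summing over $\tau$ proves the claim.

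Together with (6) and (8), the claim gives
$$\bar h(\mathbf n)=\mathbb E\,s(x)-1/g+O(T\eta).$$

Apply the same marking to each function $\mathbf 1[x_p>0]$, without the lightness indicator, and sum over $p$. This gives $h_0\ge0$ with $h_0(\emptyset)=0$ and $\bar h_0(\mathbf n)=\mathbb E\,s(x)\le2|\mathbf n|$.

**Step 3: the contradiction.** For large $t_0$, Lemma 9 applies to $h$, to $h_0$, and to the constant function 1. Therefore
$$\frac1g\le h(\emptyset)-h_0(\emptyset)+\frac1g\le6^{t+1}\cdot O(T\eta)+3C_02^{-t}=O(2^{-t}),$$
with an absolute constant. Since $2^{-t}\le2^{-t_0}/g$, this is false for large $t_0$. ∎

## 6. Semidefinite formulations

We now prove Theorem 2.

**Parameters.** Put $K=6g$ and $D=\lfloor c_1\sqrt{m/K}\rfloor$, where $c_1$ is a small absolute constant and $m$ is even. Take $n=m$, $\ell=1$, $L=2$, $R=m^{10}$ and $Q=3R$. Half of the positions have $\Xi_p=\{0,K\}$, and the other half have $\Xi_p=\{0,-1\}$.

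Proposition 8 gives $N_0=O(m^3g^2)$ and $U\le m^{O(1)}$. So we can take $m=\Theta((N/g^2)^{1/3})$. Since $g\le N^{1/6}$, we have $K\le m$ for large $N$, and
$$D=\Theta\big((N/g^5)^{1/6}\big)=\Omega(N^{1/36}).$$
It again suffices to derive a contradiction from (5).

Encode $x$ by bit vectors $u,u'\in\{0,1\}^{m/2}$, one for each half, so that $s(x)=|u|$. Call $x$ *valid* if $K|u|-|u'|=1$. For valid $x$, the vector $\sigma(x)$ has sum 0 and $\ell_1$ norm at most $m^2$.

**Step 1: removing the flows.** We construct a polynomial $\mathbf P(u,u')$ of degree $O(D)$, with values in a Hilbert space, such that
$$\big|\,\|\mathbf P(u,u')\|^2-|u|+1/g\,\big|\le1/K\qquad\text{for valid }x. \tag{9}$$

The quadratic form in (5) equals $\|q(x,z)\|^2$, where $q=\sum_\tau\tau\cdot\Gamma^{1/2}\mathbf e_\tau$. Let $\mathbb T=\mathbb R/2\pi\mathbb Z$, with Haar probability measure. Expand each indicator $\mathbf 1[z_e=j]$ in characters modulo $2Q+1$. Its coefficients have $\ell_1$ norm 1, and there are $m^{O(D)}$ conjunctions. So
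$$q(x,z)=\sum_\chi q_\chi(x)\,e^{\mathrm i\langle\chi,z\rangle},\qquad\sum_\chi\max_x\|q_\chi(x)\|\le m^{C_2D},$$
for an absolute integer constant $C_2\ge1$. The sum is finite, each $\chi\in\mathbb T^E$ has at most $D$ nonzero entries, and each $q_\chi$ has degree at most $D$. We use this formula to define $q$ for all $z\in\mathbb Z^E$.

*A window.* With $\operatorname{sinc}y=(\sin y)/y$, let
$$\Omega(z)=\prod_e\operatorname{sinc}(z_e/R)^{m^2},\qquad\widehat\Omega(\omega)=\sum_{z\in\mathbb Z^E}\Omega(z)e^{\mathrm i\langle\omega,z\rangle}.$$
The function $\operatorname{sinc}(\cdot/R)$ is the characteristic function of the uniform distribution on $[-1/R,1/R]$. So $\widehat\Omega$ is continuous and nonnegative, and it vanishes unless $|\omega_e|\le m^2/R$ for every $e$. The same holds for $\Omega^2$, with the bound $2m^2/R$. By orthogonality of characters,
$$\sum_{\partial z=\sigma}\Omega(z)e^{\mathrm i\langle\omega,z\rangle}=\int_{\mathbb T^V}\widehat\Omega(\omega+\partial^{\mathsf T}\theta)\,e^{-\mathrm i\langle\theta,\sigma\rangle}\,d\theta , \tag{10}$$
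and likewise for $\Omega^2$.

*Phases have low degree.* Suppose $|(\partial^{\mathsf T}\theta)_e|\le2m^2/R$ for all $e$ outside a set $E'$ of at most $2D$ edges. Lemma 7 gives $W$ with $|W|\le D$. After subtracting a constant from $\theta$, we have $|\theta_v|\le2m^3/R$ for all $v\notin W$. For valid $x$, this subtraction does not change $e^{-\mathrm i\langle\theta,\sigma(x)\rangle}$. Thus, on valid $x$,
$$e^{-\mathrm i\langle\theta,\sigma(x)\rangle}=\exp\Big(-\mathrm i\sum_{v\in W}\theta_v\sigma(x)_v\Big)\,e^{-\mathrm i\psi(x)}, \tag{11}$$
where $\psi$ is real and affine, with $|\psi(x)|\le m^{-4}$. The first factor depends on at most $D$ bits. Taylor-expand the second factor to degree $C_2D$. This shows that, on valid $x$, the phase (11) is within $m^{-4C_2D}$ of a polynomial of degree at most $(C_2+1)D$.

*The weighted average.* Put $Z(\sigma)=\sum_{\partial z=\sigma}\Omega(z)^2$, and note that $Z(0)\ge1$. Apply (10) to $\Omega^2$ at $\omega=0$, and use (11) with $E'=W=\emptyset$. This gives $Z(\sigma(x))=(1+O(m^{-4}))Z(0)$ for valid $x$.

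The sum of $\Omega^2$ over $\|z\|_\infty>3R$ is at most $|E|\,3^{-m^2}(7R)^{|E|}=e^{-\Omega(m^2)}$, while $\|q\|\le m^{C_2D}$ everywhere. Hence (5) gives, for valid $x$,
$$\sum_{\partial z=\sigma(x)}\Omega(z)^2\|q(x,z)\|^2=Z(0)\big(s(x)-1/g+O(m^{-3})\big). \tag{12}$$

*The polynomial.* By Parseval's identity, the left side of (12) equals $\int_{\mathbb T^E}\|G_\omega(x)\|^2d\omega$, where
$$G_\omega(x)=\sum_{\partial z=\sigma(x)}\Omega(z)\,q(x,z)\,e^{\mathrm i\langle\omega,z\rangle}.$$
By (10),
$$G_\omega(x)=\sum_\chi q_\chi(x)\int\widehat\Omega(\omega+\chi+\partial^{\mathsf T}\theta)\,e^{-\mathrm i\langle\theta,\sigma(x)\rangle}\,d\theta .$$

Fix $\omega$. If all these integrands vanish, put $P_\omega=0$. Otherwise choose $(\chi_0,\theta_0)$ with $\widehat\Omega(\omega+\chi_0+\partial^{\mathsf T}\theta_0)>0$. Taking the first such pair in a fixed countable dense list makes the choice measurable in $\omega$.

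For any contributing pair $(\chi,\theta)$, we have $|(\partial^{\mathsf T}(\theta-\theta_0))_e|\le2m^2/R$ outside the supports of $\chi$ and $\chi_0$. So (11) applies to $\theta-\theta_0$. Replace each phase $e^{-\mathrm i\langle\theta-\theta_0,\sigma(x)\rangle}$ by its polynomial approximation. This yields a polynomial $P_\omega$ of degree at most $D'=(C_2+2)D$ such that, for valid $x$,
$$\big\|e^{\mathrm i\langle\theta_0,\sigma(x)\rangle}G_\omega(x)-P_\omega(x)\big\|\le m^{-4C_2D}\sum_\chi\|q_\chi(x)\|\,I(\omega+\chi).$$
Here $I(\omega)=\int\widehat\Omega(\omega+\partial^{\mathsf T}\theta)\,d\theta$, and we have used $\widehat\Omega\ge0$.

By (10) and Parseval's identity, $\int I(\omega)^2d\omega=Z(0)$. So the right side has $L^2(d\omega)$ norm at most $m^{-3C_2D}\sqrt{Z(0)}$. The factor $e^{\mathrm i\langle\theta_0,\sigma(x)\rangle}$ does not affect norms. By (12), the $L^2$-valued polynomial $\mathbf P=Z(0)^{-1/2}(P_\omega)_\omega$ satisfies (9) for large $N$.

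**Step 2: the degree bound.** We use symmetrization and Markov's inequality, as in [NS].

Let $\mathbf P_1(u,j)$ be the mean of $\mathbf P(u,u')$ over $|u'|=j$. Let $\mathbf P_2(i,j)$ be the mean of $\mathbf P_1(u,j)$ over $|u|=i$. Define
$$F_0(i,j)=\mathbb E_{|u|=i,\,|u'|=j}\|\mathbf P\|^2,\qquad F_1(i,j)=\mathbb E_{|u|=i}\|\mathbf P_1\|^2,\qquad F_2(i,j)=\|\mathbf P_2\|^2 .$$
The mean of a product of $d$ distinct bits over a Hamming level is a polynomial of degree $d$ in the level. So $\mathbf P_2$ extends to a polynomial in real variables $(i,j)$, and $F_0,F_1,F_2$ extend to real polynomials of degree at most $2D'$. They have three properties.

- At integer points of $[0,m/2]^2$, Jensen's inequality gives $F_0\ge F_1\ge F_2$.
- At all real points, $F_2\ge0$.
- The identities $F_0(i,0)=F_1(i,0)$ and $F_1(0,j)=F_2(0,j)$ hold for all real $i,j$. Indeed, level 0 is a single point, so each identity holds at $m/2+1>2D'$ integers.

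Put $f_a(i)=F_a(i,Ki-1)$ for $a=0,1,2$, and let $T=\lfloor m/(2K)\rfloor$. Choosing $c_1$ small ensures $T\ge4(2D')^2$. Since $f_1(0)=f_2(0)$, both
$$K\big(f_0(i)-i+1/g\big)\qquad\text{and}\qquad\frac{f_1(i)-f_2(i)}{i}$$
are polynomials of degree at most $2D'$. Both have modulus at most 1 at $i=1,\dots,T$. For the first, this follows from (9). For the second, use $0\le f_1(i)-f_2(i)\le f_0(i)\le i$.

Any such polynomial has modulus at most 2 on $[0,T]$. Indeed, let $B$ be its maximum modulus there. Markov's inequality bounds its derivative by $2(2D')^2B/T\le B/2$. Every point of $[0,T]$ is within distance 1 of $\{1,\dots,T\}$, so $B\le1+B/2$.

Now evaluate at $i=1/K$, where $Ki-1=0$:
$$\frac3K-\frac1g\ \ge\ f_0(1/K)=f_1(1/K)\ \ge\ f_2(1/K)-\frac2K\ \ge\ -\frac2K .$$
This gives $K\le5g$, contradicting $K=6g$. Hence $(r+1)(N+M)>e^{D/2}$, and Theorem 2 follows. ∎
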